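\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}

\newcommand{\K}{\mathrm K}
\newcommand{\NK}{\mathrm NK}
\newcommand{\St}{\mathrm{St}}
\newcommand{\E}{\mathrm E}
\newcommand{\Gsc}{\mathrm G_{\mathrm{sc}}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\wt}{\widetilde}

\title[On the $\mathbb A^1$-invariance of $\K_2$]{On the $\mathbb A^1$-invariance of $\K_2$ modeled on Chevalley groups of rank at least three}
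\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi$ be any reduced irreducible root system of rank at least $3$. We prove that $\K_2(\Phi,R[t])=\K_2(\Phi,R)$ for every regular ring $R$ containing a field, for every unramified regular ring of mixed characteristic, and for every ind-smooth algebra over a Pr\"ufer domain. The bound on the rank is optimal. Earlier results required $\Phi$ to be simply-laced, to contain $\mathsf A_4$ and to differ from $\mathsf E_8$. The main step is a Horrocks theorem for $\K_2(\Phi,-)$ over an arbitrary commutative ring. Its proof is the same for all $\Phi$ and uses real powers of $t$ and the affine building.
\end{abstract}

\maketitle

\section{Introduction}

Quillen's $\K$-groups of a regular ring do not change when a polynomial variable is adjoined. For the unstable groups, which are attached to one fixed algebraic group, the corresponding question is a relative of the Bass--Quillen conjecture. This paper studies it for the functor $\K_2$ of split groups.

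Let $\Phi$ be a reduced irreducible root system, and let $G=\mathrm G_\Lambda(\Phi,-)$ be the Chevalley--Demazure group scheme given by a lattice $\Lambda$ between the root and weight lattices. The Steinberg group $\St(\Phi,R)$ has generators $x_\alpha(r)$, $\alpha\in\Phi$, $r\in R$. Its relations are additivity in $r$ and the Chevalley commutator formula for all pairs of non-opposite roots. One sets
\[\K_2^G(R)=\Ker\bigl(\St(\Phi,R)\to G(R)\bigr),\]
and writes $\K_2(\Phi,R)$ when $G$ is the simply-connected form $\Gsc$.

\begin{conv}
Rings are commutative and, unless stated otherwise, unital. The rank $\ell$ of $\Phi$ is at least $3$. We usually omit $\Phi$, so $\K_2(R)$ always means $\K_2(\Phi,R)$. The image of $\St(R)$ in $\Gsc(R)$ is $\E(R)$. A regular ring is \emph{unramified} if each of its local rings $(\cO,\mathfrak m)$ either contains a field or has residue characteristic $p\notin\mathfrak m^2$.
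\end{conv}

\begin{theorem}[Lindel--Popescu theorem for $\K_2$]\label{main}
Let $\Phi$ be any reduced irreducible root system of rank $\geq3$ and let $G=\mathrm G_\Lambda(\Phi,-)$. Suppose that $R$ is either an unramified regular ring or a filtered colimit of smooth algebras over a Pr\"ufer domain. Then $\K_2^G(R[t])=\K_2^G(R)$.
\end{theorem}

Fields, Dedekind domains and valuation rings are Pr\"ufer domains, and no condition is imposed on their residue fields. The proof rests on the following statement, which needs no regularity.

\begin{theorem}[Horrocks theorem for $\K_2$]\label{horrocks}
Let $\Phi$ be as above and let $R$ be any commutative ring.
\begin{enumerate}
\item The groups $\K_2(\Phi,R[t])$ and $\K_2(\Phi,R[t^{-1}])$ embed into $\K_2(\Phi,R[t^{\pm1}])$, and their intersection is $\K_2(\Phi,R)$.
\item For every monic $f\in R[t]$ the map $\St(\Phi,R[t])\to\St(\Phi,R[t]_f)$ is injective.
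\end{enumerate}
\end{theorem}

The applications given by Lavrenov, Sinchuk and Voronetsky in \cite{LSV21} now extend to all types.

\begin{corollary}\label{cor:geom}
Let $k$ be any field and let $\Phi$, $G$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item For a smooth $k$-algebra $R$ one has $\pi_1^{\mathbb A^1}(G)(R)=\mathrm{KV}_2^G(R)=\K_2^G(R)$, where $\mathrm{KV}_2^G$ is the Karoubi--Villamayor functor.
\item For a semi-local regular domain $A\supseteq k$ the map $\St(\Phi,A)\to\St(\Phi,\operatorname{Frac}A)$ is injective.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:Z}
For $\Phi$ of rank $\geq3$ and $n\geq0$ the group $\Gsc(\Phi,\ZZ[t_1,\dots,t_n])$ is presented by the Steinberg relations and the single relation $\bigl(x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)\bigr)^4=1$, where $\alpha$ is a fixed long root.
\end{corollary}

For a field $R$, Theorem~\ref{main} is due to Rehmann \cite{Re75}. For regular rings containing a field it was proved in \cite[Theorem~1.1]{LSV21} for $\mathsf A_\ell$, $\ell\geq4$, and for $\mathsf D_\ell$, $\ell\geq7$, in characteristic $\neq2$. That proof uses the Horrocks theorems of Tulenbaev \cite{Tu83} and of Lavrenov and Sinchuk \cite{LS20}. The authors of \cite{LSV21} expected the result to hold for all $\Phi$ of rank $\geq3$ in all characteristics, and Theorem~\ref{main} confirms this. As they point out, the statement fails in rank $2$ by \cite{We12}.

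The strongest earlier result known to us is Sinchuk's \cite[Theorems~1.1 and~1.3]{Si24}. It covers the simply-laced systems that contain $\mathsf A_4$ and differ from $\mathsf E_8$, over regular rings containing a field and over polynomial rings over Dedekind domains. Laurent polynomial rings were recently studied in the simply-laced case by Bhaumik \cite{Bh26}. Thus Theorem~\ref{main} adds the types
\[\mathsf A_3,\quad \mathsf D_4,\quad \mathsf E_8,\quad \mathsf F_4,\quad \mathsf B_\ell,\ \mathsf C_\ell\ \ (\ell\geq3),\]
and it enlarges the class of rings for every type. We do not treat arbitrary ramified regular rings.

Sinchuk's proof, like Tulenbaev's, depends on lifting conjugation by $t^\omega$ to a subgroup of $\St(R[t])$. This is done in \cite{Si24} for a microweight $\omega$, using explicit presentations of relative Steinberg groups. We avoid such a lifting by allowing real exponents of $t$. The effect of conjugation by $t^y$ on a relation then turns out to be locally constant in $y$, and hence constant. The price is a weaker conclusion: an element $z(t)$ is shown to be constant only after a substitution $t\mapsto t^n$. A formal argument removes this loss. The same construction, together with the properness of flag varieties, handles valuation rings.

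Several ideas are borrowed. Letting a Steinberg group act on a set of formal decompositions goes back, in this problem, to \cite{Tu83,LS20}. The affine root system was brought into it in \cite{Si24}, through Allcock's work \cite{Al16}. The double ring of Section~\ref{sec:P1} is that of Keune and Loday \cite{Ke78,Lo78}. Section~\ref{sec:glue} extends the argument of \cite[\S4]{LSV21} to all types and to rings with zero divisors. Section~\ref{sec:formal} follows the pattern of \cite[\S2]{LSV21} and uses arguments of Quillen, Vorst, Lindel and Lequain--Simis \cite{Qu76,Vo79,Li81,LeS80}; see Guo and Liu \cite{GL25} for torsors over Pr\"ufer bases. Comparing sections of $\mathbb P^1$ after the substitutions $t\mapsto t^n$ and $t\mapsto t+s$ is a device from the theory of torsors, cf.\ \cite{CF23}.

Throughout we use the centrality theorem: \emph{$\K_2(\Phi,R)$ is central in $\St(\Phi,R)$ for every commutative ring $R$ and every $\Phi$ of rank $\geq3$}; see \cite{LSV20} and the references there.

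\section{General formalism}\label{sec:formal}

In this section $K$ is a functor from rings to abelian groups, written multiplicatively. For $z\in K(R[t])$ we write $z(a)$ for its image under $t\mapsto a$, and $\NK(R)$ for the kernel of $z\mapsto z(0)$.

\begin{definition}
An element $z\in K(R[t])$ is \emph{constant} if $z=z(0)$. It is \emph{weakly constant} if $z(t^n)=z(0)$ for some $n\geq1$.
\end{definition}

\begin{definition}\label{def:datum}
A \emph{patching datum} is a homomorphism $\iota\colon B\to A$ together with an element $h\in B$ such that the sequence $0\to B\to B_h\oplus A\to A_h\to0$ is exact. We use three kinds of them:
\begin{enumerate}[label=(\alph*)]
\item $h$ is a non-zero-divisor in $B$ and in $A$, and $B/h\cong A/h$;
\item $A=B_g$, where $gB+hB=B$;
\item $A=B\oplus I$, where $I$ is an ideal on which $h$ acts bijectively.
\end{enumerate}
\end{definition}

\begin{theorem}\label{formal}
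Suppose that $K$ satisfies the following axioms.
\begin{enumerate}[label=\textnormal{(A\arabic*)}]
\item $K$ commutes with filtered colimits.
\item For every patching datum the map $K(B)\to K(B_h)\times_{K(A_h)}K(A)$ is surjective. For a datum of kind \textnormal{(c)}, moreover, the following map is bijective:
\[\Ker\bigl(K(A)\to K(B)\bigr)\to\Ker\bigl(K(A_h)\to K(B_h)\bigr).\]
\item If $R$ is local and the image of $z\in K(R[t])$ in $K(R[t^{\pm1}])$ comes from $K(R[t^{-1}])$, then $z$ is weakly constant.
\item If $R$ is a valuation ring, then every element of $K(R[t])$ is weakly constant.
\end{enumerate}
Then $\NK(R)=1$ whenever $R$ is a filtered colimit of smooth algebras over a Pr\"ufer domain.
\end{theorem}

We assume (A1)--(A4) for the rest of the section. The proof of the theorem comes after three lemmas.

\begin{lemma}\label{LG}
\begin{enumerate}
\item Let $R$ be a $B$-algebra and $z\in K(R[t])$. If $z$ is constant (respectively, weakly constant) over $R\otimes_BB_{\mathfrak q}$ for every prime $\mathfrak q$ of $B$, then $z$ is constant (respectively, weakly constant).
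\item If $\NK(R)=1$, then $\NK(S^{-1}R)=1$ for every multiplicative subset $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R\oplus tR_h[t]$ is the colimit of copies of $R[t]$ along $t\mapsto ht$, and over $R$ it forms a datum of kind (c). By (A1) and (A2), the group $\NK(R_h)$ is therefore the colimit of copies of $\NK(R)$ along $z\mapsto z(ht)$. This gives (2). It also shows that if $z\in\NK(R)$ dies over $R_h$, then $z(h^nt)=1$ for large $n$.

Suppose that $z$ is locally constant. By (A1) it is constant over $R_{h_1},\dots,R_{h_m}$ for some $h_i$ generating the unit ideal. Apply the last observation to $z((s+u)t)\,z(st)^{-1}$, viewed as an element of $\NK(R[s,t])$ in the variable $u$. We get $z((s+h_i^nu)t)=z(st)$ for all $i$ and large $n$. Write $1=\sum c_ih_i^n$ and substitute $s=\sum_{j<i}c_jh_j^n$, $u=c_i$ for $i=1,\dots,m$. This gives $z(t)=z(0)$.

If $z$ is locally weakly constant, then $z(t^{n_i})$ is constant over $R_{h_i}$ for a similar finite family. The first case applies to $z(t^{n_1\cdots n_m})$.
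\end{proof}

\begin{lemma}\label{monic}
Let $R$ be any ring and $f\in R[t]$ a monic polynomial of degree $d$. Put $\tau=t^{-1}$ and $f^*=\tau^df\in R[\tau]$. If $z\in K(R[t])$ and $z'\in K(R[\tau]_{f^*})$ have the same image in $K(R[t^{\pm1}]_f)$, then $z$ is constant and equals $z'|_{\tau=0}$. In particular, $K(R[t])\to K(R[t]_f)$ is injective.
\end{lemma}

\begin{proof}
First let $f=1$. By (A3) and Lemma~\ref{LG} both $z$ and $z'$ are weakly constant, each in its own variable. Evaluating at $1$ we obtain
\begin{equation}\label{sections}
z|_{t=0}=z|_{t=1}=z'|_{\tau=1}=z'|_{\tau=0}.
\end{equation}

Now let $f$ be arbitrary. Pass to $R[s]$ and substitute $t\mapsto t+s$, that is, $\tau\mapsto\tau/(1+s\tau)$. The polynomial $g=(1+s\tau)\,\tau^df(\tau^{-1}+s)\in R[s][\tau]$ is congruent to $1$ modulo $\tau$. The elements
\[z(t+s)\in K(R[s][\tau^{\pm1}]),\qquad z'\bigl(\tau/(1+s\tau)\bigr)\in K(R[s][\tau]_g)\]
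agree over $R[s][\tau^{\pm1}]_g$. By (A2) both come from one element $z''\in K(R[s][\tau])$. Formula \eqref{sections} for the pair $z(t+s)$, $z''$ over $R[s]$ reads $z(s)=z'|_{\tau=0}$. This is the first claim, and the case $z'=1$ gives the second.
\end{proof}

\begin{lemma}\label{poly}
If $V$ is a valuation ring of finite rank, then $\NK(V[x_1,\dots,x_n])=1$ for all $n\geq0$.
\end{lemma}

\begin{proof}
We use induction on the rank $r$. For fixed $r$ we first show, by induction on $n$ and for all $V$ of rank $r$ at once, that every $z\in\NK(V[x_1,\dots,x_n])$ is weakly constant. The case $n=0$ is (A4).

Let $n\geq1$, and let $B$ be the localization of $V[x_n]$ at all monic polynomials. By Lemma~\ref{monic} in the variable $x_n$, it suffices to show that $z$ is weakly constant over $B[x_1,\dots,x_{n-1}]$. By Lemma~\ref{LG}(1) we may replace $B$ by $B_{\mathfrak q}$, where $\mathfrak q$ is a prime. Put $\mathfrak p=\mathfrak q\cap V$.
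\begin{itemize}
\item If $\mathfrak p$ is maximal, then $B_{\mathfrak q}=V[x_n]_{\mathfrak p[x_n]}$, because any larger prime of $V[x_n]$ contains a monic polynomial. This is a valuation ring of rank $r$, and the induction on $n$ applies.
\item Otherwise $B_{\mathfrak q}[x_1,\dots,x_{n-1}]$ is a localization of $V_{\mathfrak p}[x_1,\dots,x_n]$. Its $\NK$ vanishes by the induction on $r$ and Lemma~\ref{LG}(2).
\end{itemize}

Finally, for $z\in\NK(V[x_1,\dots,x_n])$ apply this result to $z(x_{n+1}t)$. We get $z(x_{n+1}t^m)=1$ for some $m$. Putting $t=1$ gives $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formal}]
By (A1) and Lemma~\ref{LG} we may assume that $R$ is smooth over a valuation ring $V$. The intersections of $V$ with finitely generated subfields of $\operatorname{Frac}V$ are valuation rings of finite rank, and $R$ descends to one of them. By (A1) we may thus assume that $V$ has finite rank, so that $\dim R<\infty$. We prove that $\NK(\cO)=1$ for every local ring $\cO$ of $R$, by induction on $\dim\cO$. After localizing $V$ we may assume that $\cO$ belongs to a point $x$ of the closed fibre.

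Suppose that $x$ is a generic point of that fibre. Then $\cO$ is a local essentially \'etale extension of the valuation ring $V[x_1,\dots,x_d]_{\mathfrak m_V[x_1,\dots,x_d]}$. So it is a valuation ring of finite rank \cite[Tag~0ASJ]{Stacks}, and Lemma~\ref{poly} applies.

Otherwise we use Gabber's presentation lemma (\cite[Theorem~3.1.1]{CTHK}, and \cite{HK20} for finite fields). It gives an \'etale map from a neighbourhood of $x$ in the fibre to an affine space, whose restriction to the closure of $x$ is an immersion. Lifting its coordinates, we get a local essentially \'etale homomorphism $\cO_0\to\cO$ with trivial residue field extension, where $\cO_0$ is a localization of $V[x_1,\dots,x_d]$. By Lemmas~\ref{poly} and~\ref{LG}(2) we have $\NK(\cO_0)=1$.

By the local structure of \'etale maps, $\cO=(\cO_0[T]/(f))_{(\mathfrak m_0,T)}$, where $h=f(0)\in\mathfrak m_0$ and $f'(0)$ is a unit. Hence $\cO/h=\cO_0/h$. If $h=0$, we are done. If not, $\cO_0[t]\to\cO[t]$ and $h$ form a datum of kind (a). Any $z\in\NK(\cO)$ dies over $\cO_h$, by the induction hypothesis and Lemma~\ref{LG}(1). By (A2) it comes from $K(\cO_0[t])=K(\cO_0)$, so $z=1$.
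\end{proof}

\section{Proof of the main results}

The functor $\K_2(\Phi,-)$ satisfies (A1), because $\St$ and $\Gsc$ commute with filtered colimits. Axiom (A2) is Corollary~\ref{cor:A2} below. Axioms (A3) and (A4) are Theorem~\ref{local}. The proofs of those two results do not use Section~\ref{sec:formal} beyond its definitions.

\begin{proof}[Proof of Theorem~\ref{horrocks}]
Apply Lemma~\ref{monic} with $f=t$ and with $f=1$, also with $t$ and $t^{-1}$ interchanged. This gives (1). The kernel in (2) lies in $\K_2(R[t])$, since $R[t]$ embeds into $R[t]_f$. So it is trivial by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A local ring of an unramified regular ring is geometrically regular over a prime field or over $\ZZ_{(p)}$. By Popescu's theorem \cite[Theorem~1.1]{Sw98} it is a filtered colimit of smooth algebras over that base. So Theorem~\ref{formal} and Lemma~\ref{LG} settle the simply-connected case.

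For general $G$, the kernel $\mu$ of $\Gsc\to G$ is a product of group schemes $\mu_n$. The ring $R$ is reduced, so $\mu(R[t])=\mu(R)$. For $z\in\K_2^G(R[t])$ the element $z\,z(0)^{-1}$ therefore lies in $\mathrm N\K_2(\Phi,R)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
Part (1) is deduced from the $\mathbb A^1$-invariance of $\K_2^G$ in \cite[Theorem~3.6, Corollary~3.7]{LSV21}. The other inputs of that deduction hold for every $\Phi$ of rank $\geq2$. By \cite[Theorem~2.13]{LSV21}, a finitary functor with weak affine Nisnevich excision and $\mathbb P^1$-glueing is injective on $A\to\operatorname{Frac}A$. For $\K_2$ these properties are (A2) and Theorem~\ref{horrocks}(1). Since $\Gsc(A)$ embeds into $\Gsc(\operatorname{Frac}A)$, part (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
The group in question is elementary by \cite{Sta20}. Its $\K_2$ equals $\K_2(\Phi,\ZZ)$ by Theorem~\ref{main}. The latter group is generated by the left-hand side of the stated relation \cite{Be75}.
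\end{proof}

\section{Nisnevich glueing for \texorpdfstring{$\K_2(\Phi,R)$}{K2}}\label{sec:glue}

Fix a patching datum $(\iota\colon B\to A,\,h)$. The letter $\lambda$ denotes all maps induced by inverting $h$. Let $\mathcal V$ be the quotient of $\St(B_h)\times\St(A)$ by the relations $(u\lambda(w),v)\sim(u,\iota(w)v)$, $w\in\St(B)$. We write $[u,v]$ for the class of $(u,v)$.

\begin{theorem}\label{glueing}
The map $\mathcal V\to\St(A_h)$, $[u,v]\mapsto\iota(u)\lambda(v)$, is bijective.
\end{theorem}

For domains and simply-laced $\Phi$ this is proved in \cite[\S4]{LSV21}.

\begin{corollary}\label{cor:A2}
The functor $\K_2$ satisfies \textnormal{(A2)}.
\end{corollary}

\begin{proof}
If $\iota(u)=\lambda(v)$, then $[u,1]=[1,v]$. So $u=\lambda(w)$ and $v=\iota(w)$ for some $w\in\St(B)$. If $u$ and $v$ lie in $\K_2$, then so does $w$, because $B\subseteq B_h\times A$.

Now take a datum of kind (c) with retraction $\rho\colon A\to B$. If $v\in\K_2(A)$ and $\rho(v)=1$, $\lambda(v)=1$, then $v=\iota(w)$ and $w=\rho(v)=1$. This proves injectivity. For surjectivity, let $z=\iota(u)\lambda(v)\in\K_2(A_h)$ have trivial retraction. Then $z=\lambda(v_1)$ for $v_1=\iota\rho(v)^{-1}v$. We have $\rho(v_1)=1$, and $v_1\in\K_2(A)$ because $A\subseteq B\times A_h$.
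\end{proof}

\subsection{Overview of Steinberg pro-groups}
Let $B^{(k)}$ be the non-unital ring with additive group $B$ and product $a*b=h^kab$. Multiplication by $h$ gives homomorphisms $B^{(k+1)}\to B^{(k)}$, and $B^{(0)}=B$. The groups $\St(B^{(k)})$, defined by the usual presentation, form a pro-group $\St^{(\infty)}(B)$. The ring $B_h$ acts on the pro-ring $(B^{(k)})_k$: the fraction $b/h^s$ sends $a\in B^{(k+s)}$ to $ba\in B^{(k)}$.

\begin{theorem}[\cite{LSV20,Vo20,Vo23}]\label{pro}
Let $B$ be any ring and $h\in B$.
\begin{enumerate}
\item For any $\alpha,\beta\in\Phi$, the pro-group $\St^{(\infty)}(B)$ is generated by the root subgroups $x_\gamma$ with $\gamma\notin\RR\alpha+\RR\beta$.
\item There is a homomorphism $\conj\colon\St(B_h)\to\operatorname{Aut}\St^{(\infty)}(B)$ such that, for $\beta\neq-\alpha$, the automorphism $\conj(x_\alpha(u))$ acts on the root subgroup $x_\beta$ by the Chevalley commutator formula.
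\end{enumerate}
\end{theorem}

For all $\Phi$ of rank $\geq3$ this is a form of the root elimination lemma \cite[Lemma~3]{Vo23}. That lemma contains (1), and it gives a presentation of $\St^{(\infty)}(B)$ in which $x_{-\alpha}$ does not occur. On this presentation the formula in (2) defines an automorphism. The Steinberg relations between these automorphisms are then read off on the generators in (1); compare \cite[Proposition~4.3]{LSV20}.

For $u\in\St(B_h)$ and large $k$, compose $\conj(u^{-1})$ and $\conj(\iota(u)^{-1})$ with the projection to level $0$. This gives homomorphisms $\St(B^{(k)})\to\St(B)$ and $\St(A^{(k)})\to\St(A)$. We denote both by $\sigma\mapsto\sigma^u$. Any two choices of them agree at a sufficiently deep level. For $k$ large enough, depending on $u$ and $w\in\St(B)$, we have
\begin{equation}\label{conj}
\iota(\sigma^u)=\iota(\sigma)^u,\qquad \lambda(\sigma^u)=u^{-1}\lambda(\sigma)u,\qquad \sigma^{u\lambda(w)}=w^{-1}\sigma^uw.
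\end{equation}
Here $u$ and $w$ are replaced by their images under $\iota$ when $\sigma$ is defined over $A$. Indeed, it suffices to check the corresponding identities of pro-morphisms for a root element $x_\alpha(\cdot)$, on the root subgroups other than $x_{\pm\alpha}$. There they follow from Theorem~\ref{pro}(2).

Let $\Psi\subset\Phi$ be a closed subset lying in an open half-space. For a possibly non-unital ring $J$, let $U_\Psi(J)\cong J^\Psi$ be the corresponding unipotent group. By Theorem~\ref{pro}(2), if $g\in U_\Psi(B_h)$ and $k'\gg k\gg0$, then for each $\sigma\in U_\Psi(A^{(k')})$ there is $\sigma_1\in U_\Psi(A^{(k)})$ with
\begin{equation}\label{unip}
\sigma^{gu}=\sigma_1^{\,u},\qquad \lambda(\sigma_1)=\iota(g)^{-1}\lambda(\sigma)\iota(g).
\end{equation}

\subsection{Proof of Theorem~\ref{glueing}}
The definition of a patching datum gives $B^{(k)}=B_h\times_{A_h}A^{(k)}$ and $A_h=\iota(B_h)+\lambda(A^{(k)})$ for all $k$. Consequently
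\begin{equation}\label{Upatch}
U_\Psi(B^{(k)})=U_\Psi(B_h)\times_{U_\Psi(A_h)}U_\Psi(A^{(k)}),\qquad U_\Psi(A_h)=\iota\bigl(U_\Psi(B_h)\bigr)\,\lambda\bigl(U_\Psi(A^{(k)})\bigr).
\end{equation}
The first equality holds coordinatewise. The second follows by induction on $|\Psi|$. Choose $\alpha\in\Psi$ such that $U_{\Psi\setminus\alpha}$ is a normal subgroup, and write an element as $x_\alpha(\iota b)\,g'\,x_\alpha(\lambda a)$ with $g'\in U_{\Psi\setminus\alpha}(A_h)$.

Given $g\in U_\Psi(A_h)$ and a pair $(u,v)$, take $k$ large with respect to $u$. Write $g=\iota(g_1)\lambda(g_2)$ as in \eqref{Upatch} and set
\[g\cdot[u,v]=[g_1u,\;g_2^{\,u}v].\]
Let $g=\iota(g_1')\lambda(g_2')$ be another decomposition. We may assume that it has the same level, by moving the deeper one to the shallower level. By \eqref{Upatch} there is $d\in U_\Psi(B^{(k)})$ with $g_1=g_1'\lambda(d)$ and $g_2'=\iota(d)g_2$. Then \eqref{conj} gives
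\[[g_1u,\,g_2^{\,u}v]=[g_1'u\,\lambda(d^u),\,g_2^{\,u}v]=[g_1'u,\,(g_2')^uv].\]
Since $k$ may be taken arbitrarily large, the choice of the maps $\sigma\mapsto\sigma^u$ does not matter either. The last formula of \eqref{conj} shows that the result depends only on the class $[u,v]$.

Now let $g'=\iota(g_1')\lambda(g_2')$ be a second element of $U_\Psi(A_h)$, decomposed at a much deeper level. By \eqref{unip} we have $(g_2')^{g_1u}=\sigma_1^{\,u}$, where $g'g=\iota(g_1'g_1)\lambda(\sigma_1g_2)$. Hence
\[g'\cdot(g\cdot[u,v])=[g_1'g_1u,\,(\sigma_1g_2)^uv]=(g'g)\cdot[u,v].\]
So each $U_\Psi(A_h)$ acts on $\mathcal V$, and the action of a root element does not depend on $\Psi$. Every Steinberg relation lies in some $U_\Psi$, so $\St(A_h)$ acts on $\mathcal V$.

By \eqref{conj} the map $\mathcal V\to\St(A_h)$ is equivariant. Taking $g_2=1$ gives $\iota(u)\cdot[1,v]=[u,v]$. For $u=1$ we may take $k=0$ and $g_1=1$, which gives $\lambda(v)\cdot[1,1]=[1,v]$. Thus $g\mapsto g\cdot[1,1]$ is inverse to our map. \qed

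\section{\texorpdfstring{$\mathbb P^1$-glueing for $\K_2(\Phi,R)$}{P1-glueing for K2}}\label{sec:P1}

In this section $R$ is a local ring with maximal ideal $M$ and residue field $k$. We write $G=\Gsc$ and let $T$ be its split maximal torus. The goal is the following result.

\begin{theorem}\label{local}
Let $z\in\K_2(R[t])$. Suppose that the image of $z$ in $\K_2(R[t^{\pm1}])$ comes from $\K_2(R[t^{-1}])$, or that $R$ is a valuation ring. Then $z$ is weakly constant.
\end{theorem}

\subsection{Plan of the proof}
Let $R[t^{\RR}]$ be the group algebra of $\RR$, and let $R_+$ be its subring spanned by the $t^e$ with $e\geq0$. Put
\[N=\K_2(R_+)/\K_2(R),\]
and let $\nu\colon\K_2(R[t])\to N$ be the natural map.

\begin{proposition}\label{phi}
There is a homomorphism $\varphi\colon\K_2(R[t^{\pm1}])\to N$ that induces $\nu$ on $\K_2(R[t])$ and is trivial on $\K_2(R[t^{-1}])$. If $R$ is a valuation ring, then $\varphi$ is trivial.
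\end{proposition}

\begin{proof}[Proof of Theorem~\ref{local}, given Proposition~\ref{phi}]
In both cases $\nu(z)=1$, so $z=z(0)$ in $\K_2(R_+)$. This equality already holds over the monoid algebra of a finitely generated submonoid $S\subset\RR_{\geq0}$ containing $1$. The inclusion $S\subset\RR$ is a linear functional on the lattice spanned by $S$, positive on the non-zero generators of $S$. Approximate it by a rational functional with the same property and clear denominators. We get a homomorphism $S\to\ZZ_{\geq0}$ sending $1$ to some $n\geq1$. Therefore $z(t^n)=z(0)$ in $\K_2(R[t])$.
\end{proof}

We obtain $\varphi$ from a central extension of $\Gamma=\E(R[t^{\pm1}])$ by $N$, built in three steps.

\textbf{Step 1.} All parahoric subgroups at $t=0$ containing $T(R)$ receive compatible central extensions by $N$.

\textbf{Step 2.} These are assembled into a $\Gamma$-equivariant extension of the congruence subgroup of level $M$. It splits on the parahoric subgroups at $t=\infty$.

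\textbf{Step 3.} This extension is spread to $\Gamma$, using the contractibility of the building of $\E(k[t^{\pm1}])$.

\subsection{Overview of parahoric subgroups}
Let $\cA=X_*(T)\otimes\RR$. We regard a pair $a=(\alpha,e)\in\Phi\times\RR$ as the affine function $\alpha+e$ on $\cA$, with \emph{gradient} $\alpha$, and we put $x_a(r)=x_\alpha(rt^e)$. The pairs with $e\in\ZZ$ are the \emph{affine roots}. The group $\St(R[t^{\pm1}])$ is presented by the $x_a(r)$, where $a$ is an affine root and $r\in R$. The relations are additivity and the commutator formula for pairs with non-opposite gradients.

Every $\alpha\in\Phi$ lies in a plane that meets $\Phi$ in a system of type $\mathsf A_2$ or $\mathsf B_2$. So $\alpha=i\beta+\gamma$, where $i\in\{1,2\}$ and $\beta,\gamma$ is a base of this system, with $\beta$ not longer than $\gamma$. If $d,d'$ have gradients $\beta,\gamma$, then
\begin{equation}\label{decomp}
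[x_d(1),x_{d'}(r)]=x_{d+d'}(\pm r)\qquad\text{or}\qquad[x_d(1),x_{d'}(r)]=x_{d+d'}(\pm r)\,x_{2d+d'}(\pm r),
\end{equation}
according to the type. This expresses $x_{id+d'}(r)$ through root elements whose gradients differ from $\pm\alpha$.

The walls of the affine roots divide $\cA$ into facets. We write $F\leq F'$ if $F$ lies in the closure of $F'$. Define subgroups of $\Gamma$ by
\[P_F^\pm=\langle T(R),\,x_a(R):\pm a(F)\geq0\rangle,\qquad L_F=\langle T(R),\,x_a(R):a(F)=0\rangle,\]
where $a$ runs over affine roots. For the origin we have $P_0^\pm=\E(R[t^{\pm1}])$, with the sign taken literally: $P_0^+=\E(R[t])$ and $P_0^-=\E(R[t^{-1}])$. For a subgroup $H\leq\Gamma$, let $H(M)$ be the group of its elements congruent to $1$ modulo $M$. Put $\Omega=\Gamma(M)$.

For $y\in\cA$, conjugation by $t^y\in T(R[t^\RR])$ sends $x_a(r)$ to $x_\alpha(rt^{a(y)})$. If $y\in F$, it maps $P_F^+$ into $G(R_+)$. Since $R$ is local, it identifies $L_F$ with $\mathbf L(R)$, where $\mathbf L\leq G$ is the split reductive subgroup with roots $\{\alpha:\alpha(y)\in\ZZ\}$. Killing the positive powers of $t$ then gives a retraction $P_F^+\to L_F$ that commutes with reduction modulo $M$. Its kernel $U_F^+$ is the normal closure in $P_F^+$ of the $x_a(R)$ with $a(F)>0$. The group $U_F^-$ is defined symmetrically. It also follows that $P_F^+\cap P_F^-=L_F$.

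\begin{lemma}\label{parahoric}
Let $F\leq F'$. Then $U_F^\pm\subseteq P_{F'}^\pm\subseteq P_F^\pm$ and
\[P_F^\pm(M)=P_{F'}^\pm(M)\cdot\langle x_c(M):c(F)=0,\ \pm c(F')<0\rangle.\]
The set $P_F^+(M)P_F^-(M)$ does not depend on $F$.
\end{lemma}

\begin{proof}
By symmetry we take the sign $+$. Choose an alcove $C\geq F'$ and let $U=\langle x_c(R):c(C)>0\rangle\subseteq P_{F'}^+$. Let $a$ be a simple affine root for $C$, with gradient $\alpha$, and put $U^a=\langle x_c(R):c(C)>0,\ c\neq a\rangle$.

We claim that $x_a(R)$ normalizes $U^a$. The commutator formula handles the generators $x_c$ whose gradient is not $-\alpha$. The remaining ones have $c=n-a$ with $n\geq1$. Choose a plane through $\alpha$ as above. The affine roots with gradient in this plane form an affine system with three simple roots, one of which is $a$.
\begin{itemize}
\item In type $\mathsf A_2$ we have $1=a+a'+a''$. Then $c=d+d'$ for $d=a'$ and $d'=a''+n-1$.
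\item In type $\mathsf B_2$ we have $1=a_0+2a_1+a_2$, with $a_1$ short. Put $d'=a_2+n-1$. If $a=a_0$, then $c=2d+d'$ for $d=a_1$; the case $a=a_2$ is symmetric. If $a=a_1$, then $c=d+d'$ for $d=a_0+a_1$.
\end{itemize}
In each case \eqref{decomp} writes $x_c(r)$ through generators already handled. This proves the claim.

The element $w_a=x_a(1)x_{-a}(-1)x_a(1)$ permutes the root subgroups generating $U^a$. Hence $x_{-a}(R)$ normalizes $U^a$ as well.

Now let $a(F)=0$. We have $U=U^ax_a(R)$, and the image of $U^a$ in $L_F$ meets $x_a(R)$ trivially. So $U\cap U_F^+=U^a\cap U_F^+$, and this group is normalized by $x_{\pm a}(R)$. These root subgroups, for all simple $a$ vanishing on $F$, generate $L_F$ together with $T(R)$. Therefore $U\cap U_F^+$ is normal in $P_F^+=\langle L_F,U\rangle$. It contains all $x_c(R)$ with $c(F)>0$, so it equals $U_F^+$. This proves the first assertion.

The facet $F'$ determines a pair of opposite parabolic subgroups of $\mathbf L$. An element of $L_F(M)$ lies in their big cell, and its components are congruent to $1$ modulo $M$. Together with $P_F^+(M)=U_F^+(M)L_F(M)$, this gives the second assertion. Finally,
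\[P_F^+(M)P_F^-(M)=P_F^+(M)U_F^-(M)\subseteq P_{F'}^+(M)P_{F'}^-(M).\]
The opposite inclusion is clear, and any two facets are joined by a chain of incidences.
\end{proof}

We use two classical facts about a field $k$.
\begin{enumerate}[label=(F\arabic*)]
\item One has $\K_2(k[t])=\K_2(k)$ \cite{Re75}. The groups $\K_2(k)$ and $\K_2(k[t^{\pm1}])$ are generated by Steinberg symbols \cite[Corollary~6]{AM88}.
\item The group $\E(k[t^{\pm1}])$ has a Tits system of affine type. Its standard parabolic subgroups are the groups $P_F^-$ formed over $k$, for the faces $F$ of a fixed alcove \cite{Mo79}. Its building is therefore contractible \cite{AB08}.
\end{enumerate}
Symbols lift from $k$ to $R$ and from $k[t^{\pm1}]$ to $R[t^{\pm1}]$. Also, the kernel of $\St(B)\to\St(B/I)$ is always the normal closure of the $x_\alpha(I)$. So (F1) shows that $\Omega$ is the normal closure in $\Gamma$ of the $x_a(M)$. Likewise, $P_0^\pm(M)$ is the normal closure in $P_0^\pm$ of the $x_a(M)$ with $\pm a(0)\geq0$.

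\subsection{Step 1: extensions of parahoric subgroups}
The group $\wt P=\St(R_+)/\K_2(R)$ is a central extension of $\E(R_+)$ by $N$. It contains $\St(R)/\K_2(R)=G(R)$.

A \emph{word} is a finite product of letters $x_a(r)$, with $a\in\Phi\times\RR$, and letters from $T(R)$. It is \emph{null} if its value in $G(R[t^\RR])$ is $1$. A point $y\in\cA$ is \emph{admissible} for a word $w$ if $a(y)\geq0$ for all its letters $x_a(r)$. In that case, replacing each $x_a(r)$ by $x_\alpha(rt^{a(y)})$ gives an element $w_y\in\wt P$. It lifts $t^ywt^{-y}$, so $w_y\in N$ when $w$ is null.

\begin{lemma}\label{constancy}
For a null word $w$, the element $w_y\in N$ does not depend on the admissible point $y$.
\end{lemma}

\begin{proof}
The admissible set is convex, so it suffices to prove constancy near each admissible point. After a translation we may take this point to be $0$. Call a letter $x_a(r)$ \emph{strict} if $a(0)>0$.

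\emph{Case 1: all letters are strict.} Thus $w=\prod x_{\beta_i}(r_it^{e_i})$ with all $e_i>0$. Put
\[B=R[u_1,v_1,\dots,u_\ell,v_\ell],\qquad h=\prod_ju_jv_j,\qquad A=B\oplus\bigoplus_{e>0}B_h\,t^e.\]
This is a datum of kind (c). Let $\alpha_j^\vee$ be the simple coroots and let $\delta=\prod_j\alpha_j^\vee(u_j/v_j)\in T(B_h)$. Both $w$ and $w'=\prod x_{\beta_i}(\beta_i(\delta)r_it^{e_i})$ define elements of $\Ker(\K_2(A)\to\K_2(B))$. They are conjugate in $\St(A_h)$ by a lift of $\delta$, so they are equal there by centrality. By Corollary~\ref{cor:A2} they are equal in $\St(A)$. Hence they are equal over a subring $A'$ generated by $B$ and finitely many elements $t^e/h^n$ with $e>0$.

For $y=\sum y_j\alpha_j^\vee$ and $\eta>0$, consider the $R$-algebra map
\[A_h\to R[t^\RR],\qquad u_j\mapsto t^{\eta+y_j},\quad v_j\mapsto t^\eta,\quad t^e\mapsto t^e.\]
If $\eta$ is small enough and all $|y_j|\leq\eta$, it sends $A'$ into $R_+$. It takes $w$ to $w_0$ and $w'$ to $w_y$. So $w_y=w_0$ near $0$.

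\emph{Case 2: the general case.} A non-strict letter can be moved to the right past a strict letter $x_c(s)$, at the cost of replacing the latter by a product of strict letters. This follows from the torus action or from the commutator formula, unless the two gradients are opposite. In that case we first expand $x_c(s)$ by \eqref{decomp}, with $c=id+d'$ and $d(0)=c(0)/3$. All letters in this expansion are strict; this is where real exponents are used.

These moves do not change $w_y$ for admissible $y$ near $0$. So we may assume that $w=w'w''$, where all letters of $w'$ are strict and none of $w''$ are. Killing the positive powers of $t$ shows that $w''$ is null, and hence so is $w'$. Case~1 applies to $w'$.

The root letters of $w''_y$ are $x_\alpha(rt^{\alpha(y)})$ with $\alpha(y)\geq0$. By the commutator formula $w''_y=gu$, where $g\in G(R)$ and $u$ lies in the unipotent subgroup with roots $\{\alpha:\alpha(y)>0\}$ and has entries without constant terms. The image of $gu$ in $G(R_+)$ is trivial, so $g=1$. Then $u=1$, because unipotent subgroups embed into $G(R_+)$. Thus $w''_y=1$.
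\end{proof}

We denote this common value by $\nu(w)$. For words representing elements of $\K_2(R[t])$ this agrees with the earlier notation, as one sees by taking $y=0$.

For a facet $F$, let $\wt P_F$ be generated by a central subgroup $N$ and by the letters defining $P_F^+$. The relations are $w=\nu(w)$ for all null words $w$ in these letters. Evaluation at $y\in F$ defines a homomorphism $\wt P_F\to\wt P$ that is the identity on $N$. So $\wt P_F$ is a central extension of $P_F^+$ by $N$. It has the following properties.
\begin{itemize}
\item Its letters satisfy the Steinberg relations.
\item The letters of $L_F$ generate a copy of $L_F$ in it, since they evaluate into $G(R)\subset\wt P$.
\item For $F\leq F'$ there is an inclusion $\wt P_{F'}\subseteq\wt P_F$ preserving $N$ and the letters, by Lemma~\ref{constancy}.
\end{itemize}
We write $\wt P_F(M)$ for the preimage of $P_F^+(M)$.

\subsection{Step 2: the congruence subgroup}
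Let $\wt W\leq\Gamma$ be generated by $T(R)$ and the elements $w_a$. The quotient $\wt W/T(R)$ is the affine Weyl group, and $nP_F^\pm n^{-1}=P_{nF}^\pm$ for $n\in\wt W$.

\begin{proposition}\label{congruence}
There exist a central extension $\wt\Omega$ of $\Omega$ by $N$, an action of $\Gamma$ on $\wt\Omega$ that lifts conjugation and fixes $N$, and lifts $\xi_a(m)\in\wt\Omega$ of the elements $x_a(m)$, $m\in M$, with the following properties.
\begin{enumerate}
\item Each element of $\Omega$ acts as conjugation by any of its lifts.
\item The group $\wt W$ permutes the $\xi_a(m)$ in the same way as the $x_a(m)$.
\item There are $P_F^-$-equivariant homomorphic sections $s_F\colon P_F^-(M)\to\wt\Omega$, compatible with inclusions, such that $s_F(x_a(m))=\xi_a(m)$ when $a(F)\leq0$.
\item Suppose that $z=\prod g_ix_{a_i}(m_i)g_i^{-1}$ lies in $\K_2(R[t])$, where $g_i\in\St(R[t])$, $a_i(0)\geq0$ and $m_i\in M$. Then $\prod{}^{g_i}\xi_{a_i}(m_i)=\nu(z)$.
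\end{enumerate}
\end{proposition}

We construct $\wt\Omega$ as a permutation group. Let $Y_F$ be the quotient of $\wt P_F(M)\times P_F^-(M)$ by the relations $(pl,q)\sim(p,lq)$, $l\in L_F(M)$. Since $P_F^+\cap P_F^-=L_F$, the group $N$ acts freely on $Y_F$, with quotient $P_F^+(M)P_F^-(M)$. By Lemma~\ref{parahoric} the natural maps $Y_{F'}\to Y_F$, for $F\leq F'$, are therefore bijective. As $\cA$ is simply connected, they identify all $Y_F$ with a single set $Y$. It has a base point $o=[1,1]$.

Each facet gives three kinds of $N$-equivariant permutations of $Y=Y_F$:
\[\sL_F(p')[p,q]=[p'p,q],\qquad \sR_F(q')[p,q]=[p,qq'^{-1}],\qquad (g,g')[p,q]=[gpg'^{-1},\,g'qg'^{-1}].\]
Here $p'\in\wt P_F(M)$ and $q'\in P_F^-(M)$, while $g,g'\in L_F$ are congruent modulo $M$. All three are left actions. For $F\leq F'$, the actions attached to $F'$ are restrictions of those attached to $F$.

Let $R'=\{(r,r')\in R\times R:r-r'\in M\}$. For an affine root $a$ and $(r,r')\in R'$, let $X_a(r,r')$ be the permutation $(x_a(r),x_a(r'))$, computed at a facet in the wall of $a$. The wall is connected, so the choice of the facet does not matter. The two closed half-spaces are connected too, so for $m\in M$ we have
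\begin{equation}\label{half}
X_a(m,0)=\sL_F(x_a(m))\ \text{ if }a(F)\geq0,\qquad X_a(0,m)=\sR_F(x_a(m))\ \text{ if }a(F)\leq0.
\end{equation}

\begin{lemma}\label{action}
The permutations $X_a$ define an action of $\St(R'[t^{\pm1}])$ on $Y$.
\end{lemma}

\begin{proof}
Additivity is clear. If $a$ and $b$ have non-proportional gradients, their walls contain a common facet $F$. Then the commutator formula for $X_a$ and $X_b$ holds because it holds in $L_F\times L_F$.

It remains to show that $X_a$ and $X_b$ commute when they have the same gradient $\alpha=i\beta+\gamma$. Expand $X_b$ by \eqref{decomp}, with $b=id+d'$. By the relations already proved, $X_a$ commutes with every factor of this expansion, with one exception: the factor $X_d(1)$ when $\alpha$ is short in $\mathsf B_2$. In that case conjugation by $X_a$ multiplies $X_d(1)$ by a root element with gradient $2\beta+\gamma$. This element commutes with $X_d$ and $X_{d'}$, so the commutator in \eqref{decomp} is unchanged.
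\end{proof}

\begin{lemma}\label{normalize}
Let $X=X_b(r,r')$, $p\in\wt P_F(M)$ and $q\in P_F^-(M)$. Then
\begin{align*}
X\,\sL_F(p)\,X^{-1}&=\sL_F\bigl(x_b(r)\,p\,x_b(r)^{-1}\bigr)&&\text{if }b(F)\geq0,\\
X\,\sR_F(q)\,X^{-1}&=\sR_F\bigl(x_b(r')\,q\,x_b(r')^{-1}\bigr)&&\text{if }b(F)\leq0.
\end{align*}
\end{lemma}

\begin{proof}
For $b(F)=0$ both formulas follow from the definitions. Let $b(F)>0$. Take a segment from a point of the wall of $b$ to a point of $F$. We prove the first formula successively for the facets that the segment meets.

When the segment passes from a facet to a larger one, the formula persists by restriction. Suppose that it passes from $F_1$ to a face $F_2\leq F_1$. By Lemma~\ref{parahoric}, the group $\wt P_{F_2}(M)$ is generated by $\wt P_{F_1}(M)$ and the $x_c(m)$ with $c(F_1)<0=c(F_2)$ and $m\in M$. Both $b$ and $c$ increase along the segment, so their gradients are not opposite. Lemma~\ref{action} therefore expresses $XX_c(m,0)X^{-1}$ by the commutator formula. Its factors have the form $X_{ib+jc}(m',0)$ with $i\geq0$, $j\geq1$ and $m'\in M$. All these roots are non-negative on $F_2$, and the same commutator formula holds in $\wt P_{F_2}$. By \eqref{half} this proves the first formula for $p=x_c(m)$, and hence for $F_2$.

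The second formula is proved in the same way, with all signs reversed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{congruence}]
\emph{The group $\wt\Omega$.} If an element of $\St(R'[t^{\pm1}])$ has image $(g,g')\in\Gamma\times\Gamma$, it acts on $Y/N=P_0^+(M)P_0^-(M)\subseteq\Omega$ by $v\mapsto gvg'^{-1}$. The normal closure $D$ of the elements $x_a(m,0)$ maps onto $\Omega\times1$. Hence $Y/N=\Omega$, and $D$ acts transitively on $Y/N$.

An element of $\K_2(R'[t^{\pm1}])$ acts trivially on $Y/N$. It commutes with $N$, and with $D$ by centrality. So it acts on $Y$ as an element of $N$. Consequently the permutation group $\wt\Omega$ generated by $N$ and $D$ is a central extension of $\Omega$ by $N$. It acts simply transitively on $Y$.

The diagonal copy of $\St(R[t^{\pm1}])$ fixes $o$, so its $\K_2$ acts trivially. This gives an action $\kappa$ of $\Gamma$ on $Y$, which normalizes $\wt\Omega$. Put ${}^g\xi=\kappa(g)\xi\kappa(g)^{-1}$ and $\xi_a(m)=X_a(m,0)$. Property (2) follows from the standard formulas for the action of Weyl and torus elements in $\St(R'[t^{\pm1}])$. By Lemma~\ref{normalize} and \eqref{half},
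\begin{equation}\label{left}
{}^g\xi_a(m)=\sL_0\bigl(g\,x_a(m)\,g^{-1}\bigr)\qquad\text{for }g\in\St(R[t]),\ a(0)\geq0.
\end{equation}
Multiplying such equalities gives (4).

\emph{Each $\sR_F(q)$ centralizes $\wt\Omega$.} First let $F=0$. Since $\Omega=P_0^+(M)P_0^-(M)$, the group $\wt\Omega$ is generated by $N$, the elements \eqref{left}, and the elements ${}^g\xi_a(m)$ with $g\in P_0^-$ and $a(0)\leq0$. Generators of the first two kinds clearly commute with $\sR_0(q)$. By Lemma~\ref{normalize} with $r'=0$, so does $\xi_a(m)$ for $a(0)\leq0$. By the same lemma $\kappa(P_0^-)$ normalizes $\sR_0(P_0^-(M))$. This proves the claim for $F=0$.

In particular $X_a(0,m)$ centralizes $\wt\Omega$ when $a(0)\leq0$. Conjugating by $\kappa(w_a)$, we get the same for every $a$. By Lemma~\ref{parahoric} and \eqref{half}, the claim for a facet is now equivalent to the claim for any of its faces. So it holds for all $F$.

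\emph{Properties \textnormal{(1)} and \textnormal{(3)}.} We have $\kappa(x_a(m))=\xi_a(m)X_a(0,m)$, and the second factor centralizes $\wt\Omega$. So (1) holds for $x_a(m)$, and hence on the normal closure $\Omega$ of these elements.

Define $s_F(q)\in\wt\Omega$ by $s_F(q)\,o=\sR_F(q)^{-1}o=[1,q]$. This is a homomorphism, because $\sR_F$ centralizes $\wt\Omega$. It is compatible with inclusions, and $s_F(x_a(m))=\xi_a(m)$ because $X_a(m,m)$ fixes $o$. Equivariance under the root elements of $P_F^-$ follows from Lemma~\ref{normalize}.

It remains to treat $g\in T(R)$. The group $L_0=G(R)$ is generated by root elements, so $\kappa(g)$ acts on $Y_0$ as the pair $(g,g)$. As $T(R)$ lies in every $L_F$, the same is true on every $Y_F$. So $s_F$ is $T(R)$-equivariant.
\end{proof}

\subsection{Step 3: the whole group}
Fix an alcove $C$.

\begin{lemma}\label{building}
There is a central extension $H$ of $\Gamma$ by $N$ that contains $\wt\Omega$ and induces on it the given action of $\Gamma$. There are homomorphic sections $\sigma_F\colon P_F^-\to H$ for all facets $F$. They are compatible with inclusions and with conjugation by $\wt W$, and $\sigma_F(x_a(m))=\xi_a(m)$ for $m\in M$ and $a(F)\leq0$.
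\end{lemma}

\begin{proof}
For $F\leq C$ put
\[H_F=(\wt\Omega\rtimes P_F^-)\big/\{(s_F(q)^{-1},q):q\in P_F^-(M)\}.\]
By Proposition~\ref{congruence}(1),(3), the denominator is a normal subgroup. The group $H_F$ is a central extension of $\Gamma_F=\Omega P_F^-$ by $N$. For $F\leq F'\leq C$, the group $H_{F'}$ is the preimage of $\Gamma_{F'}$ in $H_F$.

The group $\Gamma$ acts on the building of $\Gamma/\Omega=\E(k[t^{\pm1}])$ from (F2). A closed chamber is a strict fundamental domain, and the stabilizers of its faces are the groups $\Gamma_F$. The building is contractible, so $\operatorname{hocolim}_F\mathrm B\Gamma_F\simeq\mathrm B\Gamma$.

The maps $\mathrm BH_F\to\mathrm B\Gamma_F$ have homotopy fibre $\mathrm BN$, and for $F\leq F'$ they form homotopy cartesian squares. By Puppe's theorem \cite{Pu74}, the induced map $\operatorname{hocolim}_F\mathrm BH_F\to\mathrm B\Gamma$ also has homotopy fibre $\mathrm BN$. By van Kampen's theorem, the fundamental group of its source is $H=\operatorname{colim}_FH_F$. Since $\pi_2(\mathrm B\Gamma)=0$, we get an exact sequence
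\[1\to N\to H\to\Gamma\to1.\]
The group $H$ is generated by the $H_F$. So $N$ is central in $H$, and $H$ acts on $\wt\Omega$ as required. For $F\leq C$ let $\sigma_F$ be the map $P_F^-\to H_F\to H$. It extends $s_F$.

An arbitrary facet has the form $nF$, with $n\in\wt W$ and a unique $F\leq C$. Put $\sigma_{nF}(npn^{-1})=\tilde n\,\sigma_F(p)\,\tilde n^{-1}$, where $\tilde n\in H$ is any lift of $n$. This is well defined, because $N$ is central and the stabilizer of $F$ in $\wt W$ lies in $L_F\subseteq P_F^-$. Two incident facets are moved into the closure of $C$ by a single $n$, so the sections are compatible with inclusions. The last assertion follows from Proposition~\ref{congruence}(2),(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{phi}]
Set $\varphi(x_a(r))=\sigma_F(x_a(r))$ for any facet $F$ with $a(F)\leq0$. The half-space $a\leq0$ is connected, so the choice of $F$ does not matter. Two affine roots with non-opposite gradients are both non-positive on some facet. Hence all Steinberg relations are respected, and we obtain a homomorphism $\varphi\colon\St(R[t^{\pm1}])\to H$ over $\Gamma$. It maps $\K_2(R[t^{\pm1}])$ to $N$. On $\St(R[t^{-1}])$ it factors through $\sigma_0$, so it kills $\K_2(R[t^{-1}])$.

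By (F1), any $z\in\K_2(R[t])$ can be written as $z_0z_1$, where $z_0\in\K_2(R)$ and $z_1$ dies in $\St(k[t])$. Both $\varphi$ and $\nu$ kill $z_0$. The element $z_1$ is a product as in Proposition~\ref{congruence}(4), and $\varphi(x_a(m))=\xi_a(m)$. So $\varphi(z_1)=\nu(z_1)$. This proves the first assertion.

Now let $R$ be a valuation ring with fraction field $Q$, and put $\Gamma^\sharp=\operatorname{colim}_{F\leq C}P_F^-$. The map $\Gamma^\sharp\to\Gamma$ is onto, since $\Gamma$ is generated by the $x_{\pm a}(R)$ with $a$ simple. We claim that it is bijective.

Let $\Delta^\sharp$ be the poset of cosets $gP_F^-$, where $g\in\Gamma^\sharp$ and $F\leq C$. It is connected. It maps $\Gamma^\sharp$-equivariantly to the analogous poset $\Delta$ for $\E(Q[t^{\pm1}])$, which is the poset of simplices of the building in (F2) for the field $Q$.

Let $F\leq F'$. By Lemma~\ref{parahoric} and since $R$ is local,
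\[P_F^-/P_{F'}^-=\mathbf L(R)/\mathbf P(R)=(\mathbf L/\mathbf P)(R),\]
where $\mathbf P$ is the parabolic subgroup of $\mathbf L$ determined by $F'$. The same holds over $Q$. The scheme $\mathbf L/\mathbf P$ is projective, so $(\mathbf L/\mathbf P)(R)=(\mathbf L/\mathbf P)(Q)$ by the valuative criterion. Thus $\Delta^\sharp\to\Delta$ is bijective on the elements lying below any given element. It is also bijective on those lying above, which are indexed by types. So it induces a covering of order complexes.

Since $\Delta$ is simply connected, this covering is an isomorphism. An element of $\Ker(\Gamma^\sharp\to\Gamma)$ acts trivially on $\Delta$, so it fixes the coset $P_C^-\in\Delta^\sharp$. It therefore lies in $P_C^-$, which embeds into $\Gamma$. The claim follows.

The sections $\sigma_F$, $F\leq C$, now combine into a section $\sigma\colon\Gamma\to H$. By $\wt W$-equivariance, $\sigma$ restricts to $\sigma_F$ for every facet $F$. So $\varphi$ factors through $\Gamma$ and is trivial on $\K_2(R[t^{\pm1}])$.
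\end{proof}

\begin{thebibliography}{LSV21}

\bibitem[AM88]{AM88} E.~Abe, J.~Morita, \emph{Some Tits systems with affine Weyl groups in Chevalley groups over Dedekind domains}, J. Algebra 115 (1988).

\bibitem[AB08]{AB08} P.~Abramenko, K.~Brown, \emph{Buildings: theory and applications}, Springer, 2008.

\bibitem[Al16]{Al16} D.~Allcock, \emph{Steinberg groups as amalgams}, Algebra Number Theory 10 (2016).

\bibitem[Be75]{Be75} H.~Behr, \emph{Explizite Pr\"asentation von Chevalleygruppen \"uber $\ZZ$}, Math. Z. 141 (1975).

\bibitem[Bh26]{Bh26} C.~Bhaumik, \emph{Stability for $K_2$ functor of simply-laced Chevalley groups over Laurent polynomial rings}, arXiv:2611.37803.

\bibitem[CF23]{CF23} K.~\v{C}esnavi\v{c}ius, R.~Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, preprint, 2023.

\bibitem[CHK]{CTHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler, B.~Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997).

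\bibitem[GL25]{GL25} N.~Guo, F.~Liu, \emph{The Bass--Quillen conjecture for torsors over valuation rings}, arXiv:2503.10163.

\bibitem[HK20]{HK20} A.~Hogadi, G.~Kulkarni, \emph{Gabber's presentation lemma for finite fields}, J. Reine Angew. Math. 759 (2020).

\bibitem[Ke78]{Ke78} F.~Keune, \emph{The relativization of $K_2$}, J. Algebra 54 (1978).

\bibitem[LS20]{LS20} A.~Lavrenov, S.~Sinchuk, \emph{A Horrocks-type theorem for even orthogonal $\K_2$}, Doc. Math. 25 (2020).

\bibitem[LSV20]{LSV20} A.~Lavrenov, S.~Sinchuk, E.~Voronetsky, \emph{Centrality of $\K_2$ for Chevalley groups: a pro-group approach}, arXiv:2009.03999.

\bibitem[LSV21]{LSV21} A.~Lavrenov, S.~Sinchuk, E.~Voronetsky, \emph{On the $\mathbb A^1$-invariance of $\K_2$ modeled on linear and even orthogonal groups}, arXiv:2110.11087.

\bibitem[LeS80]{LeS80} Y.~Lequain, A.~Simis, \emph{Projective modules over $R[X_1,\dots,X_n]$, $R$ a Pr\"ufer domain}, J. Pure Appl. Algebra 18 (1980).

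\bibitem[Li81]{Li81} H.~Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. 65 (1981).

\bibitem[Lo78]{Lo78} J.-L.~Loday, \emph{Cohomologie et groupe de Steinberg relatifs}, J. Algebra 54 (1978).

\bibitem[Mo79]{Mo79} J.~Morita, \emph{Tits' systems in Chevalley groups over Laurent polynomial rings}, Tsukuba J. Math. 3 (1979).

\bibitem[Pu74]{Pu74} V.~Puppe, \emph{A remark on ``homotopy fibrations''}, Manuscripta Math. 12 (1974).

\bibitem[Qu76]{Qu76} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976).

\bibitem[Re75]{Re75} U.~Rehmann, \emph{Pr\"asentationen von Chevalleygruppen \"uber $k[t]$}, preprint, 1975.

\bibitem[Si24]{Si24} S.~Sinchuk, \emph{On the $\mathbb A^1$-invariance of $\K_2$ of Chevalley groups of simply-laced type}, arXiv:2412.06944.

\bibitem[SP]{Stacks} \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

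\bibitem[Sta20]{Sta20} A.~Stavrova, \emph{Chevalley groups of polynomial rings over Dedekind domains}, J. Group Theory 23 (2020).

\bibitem[Sw98]{Sw98} R.~Swan, \emph{N\'eron--Popescu desingularization}, in: Algebra and geometry (Taipei, 1995), International Press, 1998.

\bibitem[Tu83]{Tu83} M.~Tulenbaev, \emph{The Steinberg group of a polynomial ring}, Math. USSR Sb. 45 (1983).

\bibitem[Vo20]{Vo20} E.~Voronetsky, \emph{Centrality of odd unitary $K_2$-functor}, arXiv:2005.02926.

\bibitem[Vo23]{Vo23} E.~Voronetsky, \emph{Cosheaves of Steinberg pro-groups}, arXiv:2305.18611.

\bibitem[Vst79]{Vo79} T.~Vorst, \emph{Localization of the $K$-theory of polynomial extensions}, Math. Ann. 244 (1979).

\bibitem[We12]{We12} M.~Wendt, \emph{On homotopy invariance for homology of rank two groups}, J. Pure Appl. Algebra 216 (2012).

\end{thebibliography}

\end{document}
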